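\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Coro}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\U}{\mathcal{U}}
\numberwithin{equation}{section}

\title[On projective equivalence on arbitrary distributions]{On projective equivalence of sub-Riemannian metrics on arbitrary distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a smooth bracket generating distribution on a connected manifold. Two sub-Riemannian metrics on $D$ are projectively equivalent when their unparameterized geodesics coincide. Jean, Maslovskaya and Zelenko asked whether such metrics form a generalized Levi-Civita pair near every stable point, and proved a version of this statement for nilpotent approximations. Sinkule and Zelenko recently answered the question for distributions of step $2$. We answer it affirmatively for all distributions, with no assumption on the step or on the regularity of $D$. We then treat the remaining points: near any point, stable or not, a projectively equivalent pair is an explicit warped product over a projectively equivalent Riemannian pair. The theorems of Weyl and Eisenhart follow for all sub-Riemannian metrics. Moreover, in dimension at least two, if $D$ fails to be a product at a single point, then every metric on $D$ is projectively rigid.
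\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dini \cite{Dini} and Levi-Civita \cite{LC} described, near generic points, the pairs of Riemannian metrics with the same unparameterized geodesics. Their answer has two features: the geodesic flow has commuting quadratic integrals, and the variables separate. The same question for sub-Riemannian metrics arises in inverse optimal control, where one wants to know whether a cost is determined by its optimal trajectories. The purpose of this paper is to show that both features persist for every sub-Riemannian structure.

Throughout, $M$ is a smooth connected manifold of dimension $n$, and $D\subset TM$ is a smooth bracket generating distribution of rank $m$. A sub-Riemannian metric on $(M,D)$ is a smooth field of inner products on $D$. Its geodesics are the projections of the normal and abnormal Pontryagin extremals. The abnormal ones depend on $D$ alone.

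\begin{Def}
Two metrics $g_1,g_2$ on $(M,D)$ are \emph{projectively} (resp.\ \emph{affinely}) \emph{equivalent at} $q$ if, near $q$, their geodesics agree up to reparameterization (resp.\ affine reparameterization). When no point is mentioned, this is required at every point. A metric is \emph{projectively rigid} if only its constant multiples are projectively equivalent to it.
\end{Def}

Given $g_1$ and $g_2$, there is a unique field $L$ of positive $g_1$-self-adjoint operators on $D$ such that
\begin{equation}\label{eq:L}
g_2=\frac{1}{\det L}\,g_1(L^{-1}\cdot,\cdot).
\end{equation}
Namely, $L=(\det S)^{1/(m+1)}S^{-1}$, where $S$ is the transition operator, $g_2=g_1(S\cdot,\cdot)$. We call a point \emph{stable} if the number of distinct eigenvalues of $L$ is constant near it. Stable points form an open dense set. In contrast with \cite{JMZ}, we do not ask them to be regular points of $D$.

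\begin{Def}\label{def:LC}
The distribution $D$ \emph{admits a product structure} at $q$ if there are local coordinates $x=(\bar x_1,\dots,\bar x_N)\in\R^{n_1}\times\dots\times\R^{n_N}$, with $N\ge2$ and $n_\ell\geq1$, in which $D=D_1\times\dots\times D_N$ for bracket generating distributions $D_\ell$ on the factors. The metrics $g_1,g_2$ form a \emph{(generalized) Levi-Civita pair} at $q$ if in such coordinates, $N=1$ being now allowed,
\begin{equation}\label{eq:LC}
g_1=\sum_{\ell=1}^N\gamma_\ell\,\bar g_\ell,\qquad
g_2=C\sum_{\ell=1}^N\frac{\gamma_\ell}{\mu_\ell\prod_j\mu_j}\,\bar g_\ell,\qquad
\gamma_\ell=\prod_{j\ne\ell}|\mu_j-\mu_\ell| .
\end{equation}
Here $\bar g_\ell$ is a metric on the $\ell$th factor, $C>0$ is a constant, and the $\mu_\ell=\mu_\ell(\bar x_\ell)$ are positive functions with pairwise distinct values, $\mu_\ell$ being constant if $n_\ell>1$. The pair has \emph{constant coefficients} if all $\mu_\ell$ are constant.
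\end{Def}

Rescaling the $\mu_\ell$ and the $\bar g_\ell$ makes $C=1$, so this is \cite[Def.~5.3]{JMZ} with $\beta_\ell=1/\mu_\ell$.

Jean, Maslovskaya and Zelenko \cite{JMZ} showed that Levi-Civita pairs are projectively equivalent, and asked whether the converse holds under a natural regularity assumption. They proved that a non-conformal projectively equivalent pair has one nontrivial quadratic integral, and that its nilpotent approximations at generic points form a Levi-Civita pair \cite[Thms.~1.4 and~1.5]{JMZ}. The converse was already known for contact and quasi-contact distributions \cite{Z}. Lin and Zelenko \cite{LZ} obtained its affine version for step $2$ distributions with ad-surjective symbols. The closest earlier result is due to Sinkule and Zelenko \cite{SZ}, who prove the converse at stable points of all step $2$ distributions and state the general case as \cite[Conj.~1.9]{SZ}. Our first theorem proves this conjecture.

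\begin{Theorem}\label{th:stable}
Let $D$ be any bracket generating distribution, and let $q$ be stable with respect to $g_1,g_2$. These metrics are projectively equivalent at $q$ if and only if they form a Levi-Civita pair at $q$.
\end{Theorem}

The second theorem drops the stability assumption. It shows that all bifurcations of eigenvalues take place in a Riemannian factor.

\begin{Theorem}\label{th:all}
Let $q\in M$ be arbitrary. The metrics $g_1,g_2$ are projectively equivalent at $q$ if and only if a neighborhood of $q$ is a product $M_0\times M_1\times\dots\times M_k$, with $k\ge0$ and $M_0$ possibly a point, on which $D=TM_0\times\Delta_1\times\dots\times\Delta_k$ and
\begin{equation}\label{eq:warped}
g_1=g_0+\sum_{i=1}^k|\det(L_0-\nu_i)|\,b_i,\qquad
L=L_0\oplus\nu_1\Id\oplus\dots\oplus\nu_k\Id,
\end{equation}
where:
\begin{enumerate}
\item $\Delta_i\ne TM_i$ is a bracket generating distribution on $M_i$, and $b_i$ is a metric on $(M_i,\Delta_i)$;
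\item $g_0$ is a Riemannian metric on $M_0$, and $L_0$ is a field of positive $g_0$-self-adjoint operators on $M_0$ such that $g_0'=(\det L_0)^{-1}g_0(L_0^{-1}\cdot,\cdot)$ is projectively equivalent to $g_0$;
\item $\nu_1,\dots,\nu_k$ are distinct positive constants which are nowhere eigenvalues of $L_0$.
\end{enumerate}
If $g_1,g_2$ are projectively equivalent on all of $M$, then $k$, the $\nu_i$, and the dimensions of the $M_i$ and of the $\Delta_i$ are the same at all points.
\end{Theorem}

Thus the local sub-Riemannian problem reduces, at every point, to the Riemannian one. We add nothing to the latter; see \cite{Mat} for Riemannian normal forms at bifurcation points.

The integrability property also holds on the whole manifold. For $\lambda\in T^*_qM$, let $v=v(\lambda)\in D_q$ be defined by $g_1(v,\cdot)=\lambda|_{D_q}$. Set
\begin{equation}\label{eq:F}
F_z(\lambda)=g_1\bigl(\adj(L-z)v,v\bigr),\qquad z\in\R,
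\end{equation}
where $\adj$ denotes the adjugate operator.

\begin{Theorem}\label{th:integrals}
If $g_1,g_2$ are projectively equivalent, then the functions $F_z$ are first integrals of the normal extremal flow of $g_1$, and they are pairwise in involution. Near a stable point where $L$ has $N$ distinct eigenvalues, $N$ of them are functionally independent almost everywhere.
\end{Theorem}

We now list some consequences. The first two extend the theorems of Weyl \cite{W} and Eisenhart \cite{E}. The first was conjectured in \cite{JMZ}, and was known under assumptions on complex abnormal extremals \cite{JMZ2} and in step $2$ \cite{SZ}. The second is \cite[Conj.~1.10]{SZ}.

\begin{Coro}\label{co:weyl}
If $n>1$, two metrics on $(M,D)$ which are conformal and projectively equivalent are constantly proportional.
\end{Coro}

\begin{Coro}\label{co:affine}
Two metrics on $(M,D)$ are affinely equivalent at a point if and only if they form a Levi-Civita pair with constant coefficients there.
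\end{Coro}

The rigidity criterion of \cite[Cor.~1.6]{JMZ} requires a condition on a dense open set, and leaves a conformal factor undetermined. One point turns out to be enough.

\begin{Coro}\label{co:rigid}
Assume $n>1$. If there is one point at which $D$ admits no product structure, then every metric on $(M,D)$ is projectively rigid. This applies in particular whenever $m=2<n$.
\end{Coro}

Let us outline the proofs. We start from the orbital diffeomorphism $\Phi$ of \cite{JMZ}, but we do not use the fundamental algebraic system studied in \cite{JMZ,LZ,SZ}. We compare instead the symplectic form with its pull-back by $\Phi$. Their ratio $R$ is invariant under the flow, so its eigenvalues are integrals. This idea comes from the Riemannian work of Matveev and Topalov \cite{TM} and of Tabachnikov \cite{T}, and \eqref{eq:F} is the formula of \cite{TM}. In our setting $\Phi$ is not known explicitly. However, $R$ preserves the Jacobi curves, and the block of $R$ that corresponds to $D$ can be computed. This gives Theorem~\ref{th:integrals} in Section~\ref{se:R}.

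The main step is Proposition~\ref{pr:key}. On a common level set of the integrals, we lift the sections of an eigendistribution of $L$ to characteristic vector fields of a single $1$-form. Such vector fields form a Lie algebra, so brackets of all lengths are handled at once. This determines $\Phi$ and leads to Theorem~\ref{th:stable} in Section~\ref{se:stable}. In Section~\ref{se:all} we show that an eigenvalue with a nonintegrable eigendistribution never meets another eigenvalue. Theorem~\ref{th:all} then follows by a splitting in the spirit of Bolsinov and Matveev \cite{BM}. The corollaries are proved in Section~\ref{se:cor}.

\section{Preliminaries}

The theorems are trivial for $n=1$, so we assume $n\ge2$, and hence $m\ge2$.

\subsection{Sub-Riemannian Hamiltonians}
Let $\pi:T^*M\to M$ be the projection, $\theta$ the Liouville form, and $\sigma=d\theta$. Our conventions are $\iota_{\vec f}\,\sigma=-df$ and $\{f,f'\}=\vec f(f')=\sigma(\vec f,\vec f')$. A vertical vector $p$ is identified with a covector, so that $\sigma(p,\xi)=\langle p,\pi_*\xi\rangle$. If $f$ is a quadratic form on the fibers, then $\theta(\vec f)=2f$.

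Let $h_i$ be the Hamiltonian of $g_i$, and $H_i=h_i^{-1}(1/2)$. Norms and orthogonality in $D$ refer to $g_1$. We write $h=h_1=\frac12|v|^2$ and $\lambda(t)=e^{t\vec h}\lambda$, and we note that $\pi_*\vec h=v$. For $\lambda\in H_1$ set
\[
W_\lambda=T_\lambda H_1\cap\ker\theta,\qquad V_\lambda=W_\lambda\cap\ker\pi_*=\{p:\langle p,v\rangle=0\}.
\]
Since $\theta(\vec h)=1$ on $H_1$, we have $TH_1=W\oplus\R\vec h$. The form $\sigma$ is nondegenerate on $W$, and $V$ is Lagrangian in $W$. The flow preserves $W$, because the Lie derivative of $\theta$ along $\vec h$ is $dh$. Finally, $\pi_*$ identifies $W_\lambda/V_\lambda$ with the hyperplane $\ker\lambda\subset T_{\pi(\lambda)}M$, which is dual to $V_\lambda$.

\subsection{Jacobi curves and ample geodesics}
The \emph{Jacobi curve} of $\lambda$ is the curve of Lagrangian subspaces $J_\lambda(t)=e^{-t\vec h}_*\bigl(\ker\pi_*|_{\lambda(t)}\bigr)$ of $T_\lambda(T^*M)$. The covector $\lambda$ is \emph{ample} if the derivatives of all orders at $t=0$ of smooth curves $l(t)\in J_\lambda(t)$ span $T_\lambda(T^*M)$. These derivatives are the vectors $(\operatorname{ad}\vec h)^jY(\lambda)$ with $Y$ a vertical vector field, so ampleness is an open condition.

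\begin{Theorem}[{\cite[Prop.~5.23]{ABR}; see \cite[Thm.~2.10, Rem.~2.11]{JMZ}}]\label{th:ample}
For every $q\in M$, the ample covectors are dense in $H_1\cap T^*_qM$.
\end{Theorem}

The next lemma is standard. We include the short proof.

\begin{Lemma}\label{le:ample}
Let $\lambda\in H_1$ be ample.
\begin{enumerate}
\item[(i)] If $e^{t\vec h}_*\xi$ is vertical for all small $t\ge0$, then $\xi=0$.
\item[(ii)] $J_\lambda(t)\cap J_\lambda(0)=\{0\}$ for all small $t>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (i), $\xi$ belongs to the Lagrangian subspaces $J_\lambda(t)$. So it is skew-orthogonal to every curve $l(t)\in J_\lambda(t)$ and to its derivatives at $0$. Hence $\xi=0$.

For (ii), choose Darboux coordinates on $T_\lambda(T^*M)$ in which $J_\lambda(t)=\{(x,B(t)x)\}$ for small $t$, with $B(t)$ symmetric and $B(0)=0$. Write $l(t)=(x,B(t)x)$ as $e^{-t\vec h}_*Y(\lambda(t))$, with $Y$ a vertical vector field. Then
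\[
\langle x,\dot B(t)x\rangle=\sigma(l,\dot l)=\sigma(Y,[\vec h,Y])=-2h(Y)\le0 .
\]
Thus $0\ge B(s)\ge B(t)$ for $0\le s\le t$. If $B(t)x=0$, it follows that $B(s)x=0$ on $[0,t]$, and $x=0$ by (i).
\end{proof}

\subsection{Orbital diffeomorphisms}
We use two results of \cite{JMZ} in the proofs of the theorems.

\begin{Prop}[{\cite[Prop.~3.4]{JMZ}}]\label{pr:orb}
Let $g_1,g_2$ be projectively equivalent at $q$. Every ample $\lambda\in H_1\cap T_q^*M$ has a neighborhood $\U\subset H_1$ with a diffeomorphism $\Phi$ from $\U$ onto an open subset of $H_2$ such that, for some smooth function $a$,
\begin{equation}\label{eq:orb}
\pi\circ\Phi=\pi,\qquad d\Phi(\vec h_1)=a\,\vec h_2\circ\Phi .
\end{equation}
\end{Prop}

\begin{Prop}[{\cite[Prop.~5.5]{JMZ}}]\label{pr:LC}
The metrics of a Levi-Civita pair are projectively equivalent. They are affinely equivalent exactly when the coefficients are constant.
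\end{Prop}

After shrinking $\U$ and replacing $\Phi$ by $-\Phi$ if necessary, $\U$ consists of ample covectors and $a>0$. An \emph{orbital diffeomorphism} will always mean a map $\Phi$ with these properties. Projecting \eqref{eq:orb} to $M$ gives $a=\sqrt{g_2(v,v)}$ and $\Phi(\lambda)|_D=a^{-1}g_2(v,\cdot)$. By \eqref{eq:L}, this reads
\begin{equation}\label{eq:PhiD}
\Phi(\lambda)|_D=c\,g_1(L^{-1}v,\cdot),\qquad c=\bigl(\det L\cdot g_1(L^{-1}v,v)\bigr)^{-1/2}=F_0^{-1/2}.
\end{equation}
Note that $a$ and $c$ are smooth on the whole of $H_1$.

\section{Recursion operator and first integrals}\label{se:R}

In this section and the next one, $g_1$ and $g_2$ are projectively equivalent. For local statements, $M$ is to be replaced by a neighborhood of the given point.

\subsection{The recursion operator}
Let $\Phi:\U\to H_2$ be an orbital diffeomorphism, and let $\vartheta=\Phi^*\theta$. Thus $\vartheta(\xi)=\langle\Phi(\lambda),\pi_*\xi\rangle$. By \eqref{eq:orb}, $\iota_{\vec h}\,d\vartheta=0$, so the flow of $\vec h$ preserves $d\vartheta$. Define $R:W\to W$ by
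\[
d\vartheta(\xi,\eta)=\sigma(R\xi,\eta),\qquad \xi,\eta\in W .
\]
The operator $R$ commutes with the flow and satisfies $\sigma(R\xi,\eta)=\sigma(\xi,R\eta)$. In particular, eigenvectors with different eigenvalues are skew-orthogonal.

For $\lambda\in H_1$, let $v^\perp=D\cap\ker\lambda$, let $P:D\to v^\perp$ be the orthogonal projection, and set $L_v=PL|_{v^\perp}$. This operator is positive and self-adjoint. In an orthonormal basis of $D$ containing $v$, one sees that
\begin{equation}\label{eq:char}
F_z(\lambda)=\det(L_v-z).
\end{equation}

\begin{Lemma}\label{le:R}
The operator $R$ preserves $V$. The induced operator $\bar R$ on $W_\lambda/V_\lambda=\ker\lambda$ preserves $v^\perp$, and $\bar R|_{v^\perp}=c\,L_v^{-1}$.
\end{Lemma}

\begin{proof}
Since $\Phi$ preserves the fibers, $d\vartheta(p,\eta)=\langle\Phi_*p,\pi_*\eta\rangle$ for $p\in V$ and $\eta\in W$. This vanishes for $\eta\in V$. As $V$ is Lagrangian, $RV\subset V$. The same identity gives
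\[
\langle p,\bar RX\rangle=\langle\Phi_*p,X\rangle,\qquad p\in V_\lambda,\quad X\in\ker\lambda .
\]
Let $X\in v^\perp$. Differentiating \eqref{eq:PhiD} along the fiber, we find $\langle\Phi_*p,X\rangle=\langle p,Y\rangle$, where
\[
Y=c\,L^{-1}\Bigl(X-\frac{g_1(L^{-1}v,X)}{g_1(L^{-1}v,v)}\,v\Bigr).
\]
This vector lies in $v^\perp\subset\ker\lambda$, so $\bar RX=Y$. Finally, $PLY=cX$.
\end{proof}

\subsection{Existence of first integrals}

\begin{Prop}\label{pr:int}
For every $z$, we have $\{h,F_z\}=0$ on $T^*M$.
\end{Prop}

\begin{proof}
Let $z_1\le\dots\le z_{m-1}$ be the eigenvalues of $L_v$. They are continuous positive functions on $H_1$. By Lemma~\ref{le:R}, each $c/z_i$ is an eigenvalue of $R$. The spectrum of $R$ is a finite set which does not change along a trajectory in $\U$. Hence $c/z_i$ is constant along such a trajectory. So is the product
\[
\prod_{i=1}^{m-1}\frac{c}{z_i}=\frac{c^{m-1}}{F_0}=c^{m+1}.
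\]
Therefore $c$, the $z_i$, and $F_z$ are constant along it. Thus $\{h,F_z\}$ vanishes at all ample covectors of $H_1$. We conclude by Theorem~\ref{th:ample}, continuity and homogeneity.
\end{proof}

Fix a connected open set $U$ of stable points. Over $U$ we have a smooth orthogonal decomposition $D=D_1\oplus\dots\oplus D_N$ into eigendistributions of $L$. Denote their ranks by $m_\ell$ and the eigenvalues by $\mu_1<\dots<\mu_N$, and write $v=v_1+\dots+v_N$ accordingly.

\begin{Lemma}\label{le:const}
If $m_\ell\ge2$, then $\mu_\ell$ is constant on $U$.
\end{Lemma}

\begin{proof}
The space $D_\ell\cap v^\perp$ is nonzero, and $L_v$ acts on it as $\mu_\ell$. By \eqref{eq:char} and Proposition~\ref{pr:int}, along any trajectory in $H_1$ the function $\mu_\ell$ is a root of one fixed nonzero polynomial. Hence $d\mu_\ell(v)=0$ for all $v\in D$. Since $D$ is bracket generating, $d\mu_\ell=0$.
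\end{proof}

We have $F_z=I_z\prod_j(\mu_j-z)^{m_j-1}$, where
\begin{equation}\label{eq:I}
I_z=\sum_{\ell=1}^N|v_\ell|^2\prod_{j\ne\ell}(\mu_j-z).
\end{equation}
By Lemma~\ref{le:const}, the ratio $F_z/I_z$ depends only on $z$. So the $I_z$ are first integrals over $U$.

\subsection{Involutivity}\label{se:invol}
Let $\Phi$ be an orbital diffeomorphism over $U$, and let $\U'$ be the dense open subset of its domain where all $v_\ell$ are nonzero. Set $\Pi_\ell=\prod_{j\ne\ell}(\mu_j-\mu_\ell)$. On $\U'$ the values $I_{\mu_\ell}=\Pi_\ell|v_\ell|^2$ alternate in sign. Hence the polynomial $z\mapsto I_z$, of degree $N-1$, has simple roots $\tau_i$ with
\[
\mu_1<\tau_1<\mu_2<\dots<\tau_{N-1}<\mu_N .
\]
These roots are smooth first integrals. The symbol $\vec I_z$ always denotes the Hamiltonian vector field computed with $z$ held fixed. Define
\[
\xi_i(\lambda)=\vec I_z(\lambda)\big|_{z=\tau_i(\lambda)},\qquad
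\mathcal I_\lambda=\operatorname{span}\{\vec I_z(\lambda):z\in\R\}.
\]
The polynomial $z\mapsto\vec I_z$ has degree $N-1$ and leading coefficient $\pm2\vec h$. So $\mathcal I$ is spanned by $\vec h,\xi_1,\dots,\xi_{N-1}$. Moreover
\begin{equation}\label{eq:projI}
\pi_*\vec I_z=2\sum_\ell\prod_{j\ne\ell}(\mu_j-z)\,v_\ell,\qquad\text{and in particular}\quad \pi_*\vec I_z\big|_{z=\mu_\ell}=2\Pi_\ell v_\ell .
\end{equation}
Therefore $\dim\mathcal I=N$.

\begin{Lemma}\label{le:xi}
We have $\xi_i\in W$ and $R\xi_i=(c/\tau_i)\xi_i$. The space $\mathcal I$ is isotropic for $\sigma$.
\end{Lemma}

\begin{proof}
Since $\{h,I_z\}=0$ and $\theta(\xi_i)=2I_{\tau_i}=0$, we have $\xi_i\in W$. The field $\xi_i$ is invariant under the flow, because $\vec I_z$ and $\tau_i$ are. Its projection $w_i=\pi_*\xi_i$ lies in $D\cap\ker\lambda=v^\perp$. By \eqref{eq:projI}, $(L-\tau_i)w_i$ is a multiple of $v$, so $L_vw_i=\tau_iw_i$.

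By Lemma~\ref{le:R}, the vector field $R\xi_i-(c/\tau_i)\xi_i$ is vertical. It is also invariant under the flow, so it vanishes by Lemma~\ref{le:ample}(i). The eigenvalues $c/\tau_i$ are distinct, whence $\sigma(\xi_i,\xi_j)=0$. Finally, $\sigma(\vec h,\xi_i)=0$ because $\xi_i$ is tangent to $H_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integrals}]
The sets $\U'$ cover a dense subset of $H_1$ over $U$. By Lemma~\ref{le:xi}, continuity and homogeneity,
\begin{equation}\label{eq:invol}
\{I_z,I_{z'}\}=0\quad\text{on }T^*U .
\end{equation}
Hence $\{F_z,F_{z'}\}=0$ over the stable points, and by density everywhere. Conservation is Proposition~\ref{pr:int}. By \eqref{eq:projI}, the coefficients of the polynomial $I_z$ have independent differentials wherever all $v_\ell\ne0$. This gives the last assertion.
\end{proof}

\section{Levi-Civita pairs at stable points}\label{se:stable}

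We keep the set $U$ and the notation above. Let $\mathcal E_\ell$ be the Lie algebra of vector fields generated by the space $\Gamma(D_\ell)$ of sections of $D_\ell$ over $U$. Set $E_\ell(q)=\{Y(q):Y\in\mathcal E_\ell\}$. We do not assume that the dimension of $E_\ell(q)$ is constant.

\subsection{Computation of the orbital diffeomorphism}

\begin{Prop}\label{pr:key}
Let $\Phi:\U\to H_2$ be an orbital diffeomorphism, and let $\lambda\in\U$ lie over $q\in U$. Then
\begin{equation}\label{eq:key}
\langle\Phi(\lambda),Y\rangle=\frac{c(\lambda)}{\mu_\ell(q)}\,\langle\lambda,Y\rangle\qquad\text{for all }Y\in E_\ell(q),\quad \ell=1,\dots,N .
\end{equation}
\end{Prop}

\begin{proof}
For $Y\in D_\ell$ this is \eqref{eq:PhiD}. If $m_\ell=1$, then $E_\ell=D_\ell$ and we are done. So let $m_\ell\ge2$, in which case $\mu_\ell$ is constant. By continuity it suffices to prove \eqref{eq:key} at a point $\lambda_0\in\U'$.

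\smallskip
\emph{Step 1: an invariant complement.} Fix a small $t>0$ for which Lemma~\ref{le:ample}(ii) holds at $\lambda_0$. For $\lambda$ near $\lambda_0$, the spaces $V'_\lambda=e^{-t\vec h}_*V_{\lambda(t)}$ form a smooth complement to $V$ in $W$. This complement is $R$-invariant, since $R$ preserves $V$ and commutes with the flow. Thus $\pi_*:V'_\lambda\to\ker\lambda$ is an isomorphism which conjugates $R$ to $\bar R$.

\smallskip
\emph{Step 2: a level set.} Let $\Sigma\subset H_1$ be a small neighborhood of $\lambda_0$ in the common level set of all the $I_z$. Since $\dim\mathcal I=N$, it is a submanifold, and $T\Sigma$ is the skew-orthogonal complement of $\mathcal I$. By Lemma~\ref{le:xi}, $\mathcal I\subset T\Sigma$. The function $c=F_0^{-1/2}$ is constant on $\Sigma$. Hence the $1$-form
\[
\beta=\Bigl(\vartheta-\frac{c}{\mu_\ell}\,\theta\Bigr)\Big|_\Sigma
\qquad\text{satisfies}\qquad
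d\beta=\Bigl(d\vartheta-\frac{c}{\mu_\ell}\,\sigma\Bigr)\Big|_\Sigma .
\]
Both $d\vartheta$ and $\sigma|_{H_1}$ have $\vec h$ in their kernel. Consequently,
\begin{equation}\label{eq:eig}
\xi\in W,\quad R\xi=r\xi\quad\Longrightarrow\quad d\vartheta(\xi,\eta)=r\,\sigma(\xi,\eta)\quad\text{for all }\eta\in TH_1 .
\end{equation}
Apply this to the $\xi_i$, and recall that $\sigma(\mathcal I,T\Sigma)=0$. We obtain $\mathcal I\subset\ker d\beta$.

\smallskip
\emph{Step 3: characteristic lifts.} Let $X\in\Gamma(D_\ell)$. For $\lambda\in\Sigma$ write
\[
X(\pi(\lambda))=X'+f\,v_\ell,\qquad X'\in D_\ell\cap v^\perp,
\]
where $X'$ and $f$ depend smoothly on $\lambda$. Let $\xi'\in V'_\lambda$ be the lift of $X'$. Since $L_vX'=\mu_\ell X'$, Lemma~\ref{le:R} and Step~1 give $R\xi'=(c/\mu_\ell)\xi'$. This eigenvalue differs from every $c/\tau_i$. So $\xi'$ is skew-orthogonal to all $\xi_i$, as well as to $\vec h$. This means that $\xi'\in T\Sigma$, and then $\xi'\in\ker d\beta$ by \eqref{eq:eig}. Set
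\[
\widetilde X=\xi'+\frac{f}{2\Pi_\ell}\,\vec I_{\mu_\ell}.
\]
This is a smooth vector field on $\Sigma$, with $\pi_*\widetilde X=X$ by \eqref{eq:projI}. It satisfies $\iota_{\widetilde X}d\beta=0$ by the above and Step~2, and $\iota_{\widetilde X}\beta=0$ by \eqref{eq:PhiD}.

\smallskip
\emph{Step 4: brackets.} The vector fields $\xi$ on $\Sigma$ with $\iota_\xi\beta=0$ and $\iota_\xi d\beta=0$ are those with $\iota_\xi\beta=0$ and $\mathcal L_\xi\beta=0$, where $\mathcal L$ is the Lie derivative. They form a Lie algebra, since $\iota_{[\xi,\eta]}=[\mathcal L_\xi,\iota_\eta]$ and $\mathcal L_{[\xi,\eta]}=[\mathcal L_\xi,\mathcal L_\eta]$. Brackets of $\pi$-related vector fields are $\pi$-related. Hence every $Y\in\mathcal E_\ell$ has a lift $\widetilde Y$ to $\Sigma$ with $\beta(\widetilde Y)=0$. Evaluated at $\lambda_0$, this is \eqref{eq:key}.
\end{proof}

\begin{Coro}\label{co:direct}
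At every $q\in U$, the sum $E_1(q)+\dots+E_N(q)$ is direct.
\end{Coro}

\begin{proof}
Suppose that $\sum_\ell Y_\ell=0$ with $Y_\ell\in E_\ell(q)$. By Theorem~\ref{th:ample} and Propositions~\ref{pr:orb} and~\ref{pr:key}, we have $\langle\lambda,\sum_\ell\mu_\ell^{-1}Y_\ell\rangle=0$ for $\lambda$ in a nonempty open subset of $H_1\cap T^*_qM$. The cone over such a set is open, so $\sum_\ell\mu_\ell^{-1}Y_\ell=0$. Iterating, $\sum_\ell\mu_\ell^{-s}Y_\ell=0$ for all integers $s\ge0$. The $\mu_\ell$ are distinct, so all $Y_\ell$ vanish.
\end{proof}

\subsection{Separation of variables}
Set $\kappa_\ell=\Pi_\ell|v_\ell|^2$. Up to sign, $\kappa_\ell/2$ is the Hamiltonian of the metric $\bar g_\ell=|\Pi_\ell|^{-1}g_1|_{D_\ell}$ on $D_\ell$.

\begin{Lemma}\label{le:brackets}
For $j\ne\ell$ we have
\[
d\mu_\ell|_{D_j}=0,\qquad\{\kappa_j,\kappa_\ell\}=0,\qquad[\Gamma(D_j),\Gamma(D_\ell)]\subset\Gamma(D_j)+\Gamma(D_\ell).
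\]
\end{Lemma}

\begin{proof}
The function $\kappa_\ell$ is obtained by substituting $z=\mu_\ell$ in $I_z$. Hence
\begin{equation}\label{eq:dk}
dI_z\big|_{z=\mu_\ell}=d\kappa_\ell-e_\ell\,d\mu_\ell,\qquad e_\ell=\partial_zI_z\big|_{z=\mu_\ell}.
\end{equation}
Take a covector with $0\ne v\in D_j$. At this covector $d\kappa_\ell=0$, and $e_\ell\ne0$ by \eqref{eq:I}. Evaluating \eqref{eq:dk} on $\vec h$ gives $d\mu_\ell(v)=0$, which is the first relation.

It follows that $\{\kappa_j,\mu_\ell\}=\{\kappa_\ell,\mu_j\}=0$, and of course $\{\mu_j,\mu_\ell\}=0$. So \eqref{eq:invol} and \eqref{eq:dk} give the second relation.

Let $(X_r)$ and $(Y_s)$ be local orthonormal frames for $\bar g_j$ and $\bar g_\ell$. The second relation reads
\[
\sum_{r,s}\langle\lambda,X_r\rangle\langle\lambda,Y_s\rangle\langle\lambda,[X_r,Y_s]\rangle=0\qquad\text{for all }\lambda .
\]
Replace $\lambda$ by $\lambda+\eta$, where $\eta$ annihilates $D_j+D_\ell$, and subtract. The numbers $\langle\lambda,X_r\rangle$ and $\langle\lambda,Y_s\rangle$ are arbitrary, so $\langle\eta,[X_r,Y_s]\rangle=0$. This is the third relation.
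\end{proof}

\begin{Prop}\label{pr:stable}
The $E_\ell$ are smooth subbundles, and $TU=E_1\oplus\dots\oplus E_N$. Near each point of $U$ there are coordinates $(\bar x_1,\dots,\bar x_N)$, with $E_\ell$ tangent to the $\ell$th factor, in which $g_1,g_2$ have the form \eqref{eq:LC} and the $\mu_\ell$ are the eigenvalues of $L$.
\end{Prop}

\begin{proof}
By Lemma~\ref{le:brackets}, the space $\Gamma(D_\ell)+\mathcal E_j$ is stable under brackets with $\Gamma(D_j)$. By the Jacobi identity it is stable under brackets with $\mathcal E_j$. Hence $[\Gamma(D_\ell),\mathcal E_j]\subset\Gamma(D_\ell)+\mathcal E_j$. So, for any set $A$ of indices and any $\ell\in A$, the space $\mathcal E_A=\sum_{j\in A}\mathcal E_j$ is stable under brackets with $\Gamma(D_\ell)$, and therefore with $\mathcal E_\ell$. Thus $\mathcal E_A$ is a Lie algebra.

Take for $A$ the set of all indices. Since $D$ is bracket generating, $\sum_\ell E_\ell(q)=T_qM$, and this sum is direct by Corollary~\ref{co:direct}. The functions $\dim E_\ell(q)$ are lower semicontinuous and add up to $n$, so they are equal to constants $n_\ell$. Hence the $E_\ell$ are smooth subbundles, and all their partial sums are involutive. Let $\bar x_\ell$ consist of $n_\ell$ independent local first integrals of $\bigoplus_{j\ne\ell}E_j$. Then $(\bar x_1,\dots,\bar x_N)$ is a coordinate system in which $E_\ell$ is tangent to the $\ell$th factor. We take its range to be a box, and denote the dual coordinates by $\bar p_\ell$.

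A function annihilated by $D_j$ is annihilated by $E_j$. So Lemma~\ref{le:brackets} gives $\mu_\ell=\mu_\ell(\bar x_\ell)$. If $n_\ell>1$, then $m_\ell>1$, and $\mu_\ell$ is constant by Lemma~\ref{le:const}.

Since $D_\ell\subset E_\ell$, the function $\kappa_\ell$ depends only on $(x,\bar p_\ell)$. For $j\ne\ell$ we thus have
\[
0=\{\kappa_j,\kappa_\ell\}=\frac{\partial\kappa_j}{\partial\bar p_j}\cdot\frac{\partial\kappa_\ell}{\partial\bar x_j}-\frac{\partial\kappa_\ell}{\partial\bar p_\ell}\cdot\frac{\partial\kappa_j}{\partial\bar x_\ell}.
\]
The two terms are homogeneous in $\bar p_j$ of degrees $1$ and $2$ respectively, so each vanishes. As $\bar p_j$ varies, $\partial\kappa_j/\partial\bar p_j=2\Pi_jv_j$ runs over $D_j$. Hence, for fixed $\bar p_\ell$, the function $x\mapsto\kappa_\ell(x,\bar p_\ell)$ is annihilated by $D_j$, and so by $E_j$. Therefore $\kappa_\ell=\kappa_\ell(\bar x_\ell,\bar p_\ell)$.

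The quadratic form $\kappa_\ell$ determines both $D_\ell$ and $\bar g_\ell$. So $(D_\ell,\bar g_\ell)$ is a sub-Riemannian structure on the $\ell$th factor, bracket generating by the definition of $E_\ell$. As $|\Pi_\ell|=\gamma_\ell$, we get $g_1=\sum_\ell\gamma_\ell\bar g_\ell$. The formula for $g_2$ follows from \eqref{eq:L}, with the constant $C=\prod_j\mu_j^{1-m_j}$.
\end{proof}

Theorem~\ref{th:stable} follows from Propositions~\ref{pr:stable} and~\ref{pr:LC}.

\section{Projective equivalence at arbitrary points}\label{se:all}

\subsection{Eigenvalues with nonintegrable eigendistributions}
Let $g_1,g_2$ be projectively equivalent on $M$, and let $M^\circ$ be the set of stable points. Over $M^\circ$, define an endomorphism $K$ of the tangent bundle by $K|_{E_\ell}=\mu_\ell^{-1}\Id$. Proposition~\ref{pr:key} says that, over $M^\circ$, every orbital diffeomorphism is given by
\begin{equation}\label{eq:K}
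\Phi(\lambda)=c(\lambda)\,\lambda\circ K .
\end{equation}

\begin{Lemma}\label{le:K}
The field $K$ extends smoothly to $M$. The extension preserves $D$ and equals $L^{-1}$ on $D$. The operator it induces on $TM/D$ has constant characteristic polynomial.
\end{Lemma}

\begin{proof}
Let $q\in M$, and let $\Phi:\U\to H_2$ be an orbital diffeomorphism such that $\U$ meets $T_q^*M$. This intersection spans $T_q^*M$. So there is a coframe $\lambda_1,\dots,\lambda_n$ near $q$ which takes its values in $\U$. The equations $\lambda_i\circ K=\Phi(\lambda_i)/c(\lambda_i)$ define a smooth field near $q$. By \eqref{eq:K}, it agrees with $K$ on the dense set $M^\circ$. The assertion on $D$ follows by continuity.

Over $M^\circ$, the eigenvalues on $TM/D$ are the $\mu_\ell^{-1}$ for which $n_\ell>m_\ell$, with multiplicities $n_\ell-m_\ell$. They are locally constant. Thus the coefficients of the characteristic polynomial are smooth functions on $M$ whose differentials vanish on a dense set.
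\end{proof}

Let $\nu_1^{-1},\dots,\nu_k^{-1}$ be the distinct roots of this polynomial. Near every stable point, the $\nu_i$ are exactly the eigenvalues $\mu_\ell$ for which $D_\ell\ne E_\ell$.

\begin{Prop}\label{pr:nocollision}
The multiplicity of each $\nu_i$ as an eigenvalue of $L$ is constant on $M$.
\end{Prop}

\begin{proof}
Let $\nu=\nu_i$. Its multiplicity is locally constant on $M^\circ$; let $r\ge2$ be its minimum there. By continuity, the multiplicity is at least $r$ on all of $M$. Consider the first integral
\[
G=\partial_z^{\,r-1}F_z\big|_{z=\nu}.
\]
Diagonalize $L$ in \eqref{eq:F}. At a point where the multiplicity is $r$, the function $G$ is a nonzero multiple of the squared norm of the component of $v$ in $\ker(L-\nu)$. At a point where the multiplicity is larger, $G$ vanishes on the whole fiber. Let $A$ be the set of points of the second kind. It is closed and different from $M$. Suppose that it is nonempty, and choose a boundary point $q_0\in A$.

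Let $\lambda_0\in H_1$ be ample over $q_0$. The map $(t,\lambda)\mapsto\pi(\lambda(t))$, with $\lambda\in H_1\cap T^*_{q_0}M$, is a local diffeomorphism at $(t,\lambda_0)$ for small $t>0$. Indeed, by Lemma~\ref{le:ample}(ii) the space $e^{t\vec h}_*V_{\lambda_0}$ projects onto $\ker\lambda_0(t)$, and the velocity is transverse to this hyperplane. Since $M^\circ$ is dense and ampleness is open, there are $\lambda$ over $q_0$ and $t_1>0$ such that $\lambda_1=\lambda(t_1)$ is ample and $q_1=\pi(\lambda_1)$ is stable. Note that $G(\lambda_1)=G(\lambda)=0$.

If $q_1\in A$, then $A$ contains a neighborhood of $q_1$. So $G$ vanishes near $\lambda_1$, and hence near $\lambda$. As $G$ is polynomial on the fibers, it vanishes over a neighborhood of $q_0$. This is impossible, because $q_0$ is a boundary point of $A$.

Hence $q_1\notin A$. Use the coordinates of Proposition~\ref{pr:stable} near $q_1$, and let $\ell$ be the index with $\mu_\ell=\nu$. Then $v_\ell(\lambda_1)=0$. We have $h=\sum_j\bar h_j/\gamma_j$, where $\bar h_j(\bar x_j,\bar p_j)$ is the Hamiltonian of $\bar g_j$, and no $\gamma_j$ depends on $\bar x_\ell$. Both $\bar h_\ell$ and $d\bar h_\ell$ vanish when $\bar p_\ell$ annihilates $D_\ell$. So, along any extremal starting with $v_\ell=0$, the coordinates $(\bar x_\ell,\bar p_\ell)$ are constant, and the equations for the other coordinates do not involve them.

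Since $D_\ell\ne E_\ell$, there is a nonzero covector $p$ on the $\ell$th factor which annihilates $D_\ell$ at $\bar x_\ell(q_1)$. By the preceding paragraph, $t\mapsto\lambda_1(t)+sp$ is an extremal for every $s\in\R$. Thus $e^{t\vec h}_*p$ is vertical for all small $t$. This contradicts Lemma~\ref{le:ample}(i) at $\lambda_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:all}}

\emph{Necessity.} We may assume that the metrics are projectively equivalent on all of $M$. By Proposition~\ref{pr:nocollision}, each $\Delta_i=\ker(L-\nu_i)$ is a smooth subbundle of $D$. Together with Lemma~\ref{le:K}, this shows that $\nu_i^{-1}$ has constant algebraic multiplicity as an eigenvalue of $K$. Hence
\[
T_i=\ker(K-\nu_i^{-1})^n\quad(1\le i\le k),\qquad T_0=\operatorname{im}\prod_{i=1}^k(K-\nu_i^{-1})^n
\]
are smooth subbundles, and $TM=T_0\oplus\dots\oplus T_k$. Moreover, $D=T_0\oplus\Delta_1\oplus\dots\oplus\Delta_k$ is an orthogonal $L$-invariant decomposition, and $\Delta_i\subsetneq T_i$. Set $g_0=g_1|_{T_0}$ and $L_0=L|_{T_0}$. No $\nu_i$ is an eigenvalue of $L_0$ at any point, so we can define
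\[
b_i=|\det(L_0-\nu_i)|^{-1}\,g_1|_{\Delta_i}.
\]

Near a stable point, each $T_i$ with $i\ge1$ is one of the $E_\ell$, say $E_{\ell(i)}$. The bundle $T_0$ is the sum of the remaining $E_\ell$, whose indices form a set $B$. So all partial sums of the $T_i$ are involutive on $M^\circ$, and by continuity on $M$. As before, every point has a coordinate box $M_0\times\dots\times M_k$ in which $T_i$ is tangent to $M_i$.

Near a stable point put $\gamma_\ell^0=\prod_{j\in B\setminus\{\ell\}}|\mu_j-\mu_\ell|$ for $\ell\in B$. Since multiple eigenvalues are constant, we have
\begin{equation}\label{eq:gammas}
\gamma_\ell=\gamma_\ell^0\prod_{i=1}^k|\nu_i-\mu_\ell|\quad(\ell\in B),\qquad
\gamma_{\ell(i)}=\mathrm{const}\cdot|\det(L_0-\nu_i)| .
\end{equation}
By Proposition~\ref{pr:stable}, the following therefore holds on $M^\circ$. The coefficients of $g_0$ and $L_0$ have zero derivatives along $M_1,\dots,M_k$. The coefficients of the Hamiltonian of $b_i$ have zero derivatives along $M_j$ for every $j\ne i$. By continuity the same holds on the whole box. Thus $(g_0,L_0)$ is defined on $M_0$, and $(\Delta_i,b_i)$ on $M_i$. This gives \eqref{eq:warped}. Each $\Delta_i$ is bracket generating because $D$ is.

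In the first identity of \eqref{eq:gammas}, the factor $\prod_i|\nu_i-\mu_\ell|$ depends only on $\bar x_\ell$ and can be absorbed into $\bar g_\ell$. So $(g_0,g_0')$ is a Levi-Civita pair at the points of a dense open subset of $M_0$. For Riemannian metrics with Levi-Civita connections $\nabla$ and $\nabla'$, projective equivalence is the closed pointwise condition $(\nabla'_XX-\nabla_XX)\wedge X=0$ for all $X$. Hence it holds on all of $M_0$. The last sentence of the theorem is clear, since the $\nu_i$, $T_i$ and $\Delta_i$ were defined globally.

\smallskip
\emph{Sufficiency.} Assume that $g_1$ and $L$ have the stated form. Near a stable point of the pair $(g_0,g_0')$, Proposition~\ref{pr:stable} (or a trivial argument if $\dim M_0\le1$) puts this pair in the form \eqref{eq:LC}, with the eigenvalues of $L_0$ as the functions $\mu_\ell$. Reading \eqref{eq:gammas} in the opposite direction, we see that $(g_1,g_2)$ is a Levi-Civita pair at all points lying over it. These points are stable and form a dense open set $O$. By Proposition~\ref{pr:LC}, the metrics are projectively equivalent on $O$.

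On the whole product define
\[
K=L_0^{-1}\oplus\nu_1^{-1}\Id_{TM_1}\oplus\dots\oplus\nu_k^{-1}\Id_{TM_k},\qquad
\Psi(\lambda)=c(\lambda)\,\lambda\circ K .
\]
The operator $K$ is invertible and equals $L^{-1}$ on $D$. So $\Psi$ is a fiber-preserving diffeomorphism from $H_1$ onto $H_2$. By \eqref{eq:K}, it coincides with an orbital diffeomorphism near each ample covector over $O$. Hence $d\Psi(\vec h_1)=a\,\vec h_2\circ\Psi$ on a dense set, and therefore everywhere. The two metrics thus have the same normal geodesics up to reparameterization, and their abnormal geodesics always agree. \qed

\begin{rk}
Unstable points do occur with $k\geq1$. Let $g_0$ be the Euclidean metric on $M_0=\R^2$, and let $L_0=\Id+xx^{T}$. Then $g_0'$ is the round metric in the gnomonic chart. Take $\nu_1=1/2$, and any $(M_1,\Delta_1,b_1)$ with $\Delta_1\ne TM_1$. The pair \eqref{eq:warped} is projectively equivalent. It is not a Levi-Civita pair at the points with $x=0$, where the eigenvalues $1$ and $1+|x|^2$ meet.
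\end{rk}

\section{Consequences on rigidity}\label{se:cor}

\begin{proof}[Proof of Corollary~\ref{co:weyl}]
For conformal metrics $L$ is scalar, so every point is stable. The only eigenvalue has multiplicity $m\ge2$, and it is constant by Lemma~\ref{le:const}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:affine}]
By \cite[Prop.~4.7]{JMZ}, the transition operator of metrics which are affinely equivalent on a connected open set has constant eigenvalues there. So $L$ has constant eigenvalues, and the point is stable. Theorem~\ref{th:stable} and Proposition~\ref{pr:LC} give the statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:rigid}]
Let $g_1,g_2$ be projectively equivalent, and apply Theorem~\ref{th:all} at a point where $D$ admits no product structure. Only one factor has positive dimension. It is not $M_0$, because $T\R^n$ is a product for $n>1$. So $k=1$ and $M_0$ is a point. By the last sentence of the theorem this holds at all points, with the same $\nu_1$. Thus $L=\nu_1\Id$ on $M$, and $g_2$ is a constant multiple of $g_1$. Finally, a product of bracket generating distributions has rank $2$ only if it has two one-dimensional factors, which forces $n=2$.
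\end{proof}

\begin{rk}
Corollary~\ref{co:rigid} is locally sharp. If $D=D_1\times D_2$ near a point, then the metrics $\bar g_1+\bar g_2$ and $\bar g_1+2\bar g_2$ are affinely equivalent there. So, for $n>1$, a germ of distribution carries a metric which is not projectively rigid if and only if it admits a product structure.
\end{rk}

\end{document}
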